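\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Hab}{\mathbf{H}_{\mathrm{ab}}}
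\newcommand{\tl}{\tilde{\lambda}}
\newcommand{\tS}{\tilde{S}}
\newcommand{\tJ}{\tilde{J}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}

\title{The Griffiths group of an ordinary Calabi-Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an ordinary Calabi-Yau threefold in characteristic $p$ which
cannot be defined over $\Fpb$ has a Griffiths group of infinite rank, provided
$p$ is large compared with its degree. This carries the theorem of Clemens and
Voisin over to positive characteristic, with no assumption that the threefold
is general in moduli. The cycles lie on surfaces of one fixed degree. They are
obtained by deforming surfaces with two nodes along curves given in canonical
coordinates by $q_2=q_1^{p^e}$, and they are detected by extensions of the
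ordinary crystal of the threefold.
\end{abstract}

\maketitle

\section*{Introduction}

On a curve or a surface, homological and algebraic equivalence of cycles agree
up to torsion. Calabi-Yau threefolds gave the first examples where they differ.
The difference is measured by the \emph{Griffiths group} $\Griff(X)$ of
homologically trivial $1$-cycles modulo algebraic equivalence. Griffiths
\cite{G} found an element of infinite order in it for a very general complex
quintic, and Clemens \cite{C} proved that the rank is infinite. Voisin \cite{V}
extended this to the very general deformation of any non-rigid complex
Calabi-Yau threefold. Her cycles are divisors on surfaces in $X$. They exist
because rational cohomology classes are dense among real ones and because of
the Lefschetz theorem on $(1,1)$-classes.

Neither of these tools is available in characteristic $p$, and much less is
known there. Fakhruddin \cite{Fk} treated the Ceresa cycle of the generic
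curve. Over $\Fpb$ the Griffiths group is expected to be torsion; it was
studied by Schoen \cite{So} and by Gordon and Joshi \cite{GJ}, partly under the
Tate conjecture. On the other hand, \emph{ordinary} Calabi-Yau threefolds have
a good deformation theory. Stienstra \cite{S}, following \cite{D1}, described
their crystals by canonical coordinates and a prepotential. Canonical lifts
were constructed in \cite{AZ,BrT}, and Brantner \cite{Br} used them to
determine the cohomology classes of $1$-cycles over $\Fpb$.

In this paper we apply the theory of ordinary crystals to pairs consisting of a
threefold and a surface in it, and reach the cycles whose cohomology class is
zero. By a Calabi-Yau threefold we mean a smooth projective geometrically
connected threefold with trivial canonical bundle and $H^1(\cO)=H^2(\cO)=0$.
The main result is Theorem \ref{main}:

\smallskip
\emph{For every $d$ there is a number $p_0(d)$ with the following property. Let
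$X$ be an ordinary Calabi-Yau threefold over an algebraically closed field of
characteristic $p>p_0(d)$, having a projective embedding of degree at most $d$.
If $X$ cannot be defined over $\Fpb$, then $\Griff(X)\otimes\QQ$ has infinite
dimension.}
\smallskip

\noindent
One transcendental parameter is enough, however special the curve which it
traces in the moduli space. For instance, the theorem applies to the quintic
$$
X_0^5+X_1^5+X_2^5+X_3^5+X_4^5=\psi X_0X_1X_2X_3X_4
$$
with $\psi$ transcendental over $\Fp$ and $p\equiv1\bmod 5$ large, because the
fibre $\psi=0$ is then ordinary. If the Griffiths group over $\Fpb$ is torsion,
as expected, the condition on the field of definition is also necessary.

The main difficulty is to produce cycles. We show in Theorem \ref{density},
where $X$ need not be ordinary, that surfaces with a divisor class not coming
from $X$ are Zariski dense in a sufficiently ample linear system $|L|$. The
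idea is the following. Put $N=\dim|L|$ and let $X$ move in a one-parameter
family. The surfaces with two nodes then form a variety of dimension $N-1$. Let
$\delta_1,\delta_2$ be the exceptional curves on the resolution of an ordinary
one. The obstruction to deforming the class of $\delta_i$ is a point $q_i$ of
the formal Brauer group $\widehat{\mathbb G}_m^N$, and its leading term is a
point $v_i$ of $\PP^{N-1}$. Suppose that $v_2$ is the image of $v_1$ under the
$e$-th power of Frobenius. Then the equation
$$
q_2=q_1^{p^e}
$$
has a branch of solutions along which both nodes are smoothed while the class
$\delta_2-p^e\delta_1$ survives. Hrushovski's theorem on graphs of Frobenius
\cite{H,Va} supplies a dense set of such surfaces.

This needs several transversality statements. In Section \ref{sec0} we prove
them in characteristic $0$ from the Ax-Schanuel theorem \cite{BT,BCFN}. That
theorem was used in a similar way in \cite{ES,KU} to find complex Hodge loci.
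In Section \ref{secp} we transfer them to large characteristic, where the
conjugate filtration is in general position because it is horizontal. Section
\ref{secnodes} contains the construction just sketched; formal branches in
Serre-Tate coordinates also serve to prove a density statement in \cite{ST}. In
Section \ref{secext} we show that the cycles generate a group of infinite rank.
The use of divisors on surfaces in $X$, and of their infinitesimal invariants,
is Voisin's \cite{V}.

The bound $p_0(d)$ comes from a compactness argument and is not made explicit.
We prove nothing about small primes, nor about the Griffiths group of
non-ordinary threefolds.

\section{Surfaces in a Calabi-Yau threefold in characteristic $0$}
\label{sec0}

We first fix notation which will be used in all characteristics. Let $K$ be a
field with a derivation $\partial$, and let $X$ be a Calabi-Yau threefold over
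$K$ whose Kodaira-Spencer class satisfies
\begin{equation}\label{eq:KS}
\kappa(\partial)\neq0\quad\textrm{in}\quad H^1(X,T_X).
\end{equation}
Let $L$ be a sufficiently high power of an ample line bundle and put
$N=\dim|L|$. For $r=0$ or $2$ let $B_r$ be the variety of surfaces $S\in|L|$
with $r$ marked ordinary double points $x_i$ and no other singularities. It is
smooth and geometrically irreducible of dimension $N-r$. We write $B$ for
either variety and $b$ for its dimension.

Let $\tS$ be the minimal resolution of $S$. Let $V\subset H^2_{dR}(\tS)$ be the
orthogonal complement of $H^2_{dR}(X)$ and of the exceptional curves. This is a
vector bundle on $B$, and $\Fil^2V=H^0(S,L)$ has rank $N$. Put $H=H^3_{dR}(X)$.
On $B_0$ we also have the logarithmic cohomology
$E=H^3(X,\Omega^\bullet_X(\log S))$ and the residue sequence
\begin{equation}\label{eq:residue}
0\longrightarrow H\longrightarrow E\longrightarrow V(-1)\longrightarrow0 .
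\end{equation}
The cup products on $H$ and on $V$ are written $\langle\:,\:\rangle$.

A \emph{tangent vector} at a field-valued point of $B$ is a derivation of the
local ring into that field whose restriction to $K$ is a multiple of
$\partial$. It is \emph{vertical} if the restriction is zero. The tangent
vectors form a space $\Theta$ of dimension $b+1$. For $w\in\Theta$ we write
$\nabla_w$ for the Gauss-Manin connection and
$\theta_w:\Fil^i/\Fil^{i+1}\rightarrow\Fil^{i-1}/\Fil^i$ for the induced linear
map.

\emph{In the rest of this section $K$ is algebraically closed of characteristic
$0$.} Note that $H^0(T_X)=H^0(\Omega^2_X)=0$.

\begin{lemma}\label{torelli}
If $w\neq0$, then $\theta_w$ is not zero on $\Fil^2V$.
\end{lemma}
\begin{proof}
Let $\sigma$ be an equation for $S$ and let $Z$ be the set of nodes. Let $\cA$
be the sheaf of differential operators of order at most $1$ on $L$, an
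extension of $T_X$ by $\cO_X$. The map $\cA\rightarrow L$, $D\mapsto D\sigma$,
has image $I_ZL$. Its kernel $\cT$ is the sheaf of vector fields tangent to
$S$, an extension of $T_S$ by $T_XL^{-1}$. The vector $w$ has a Kodaira-Spencer
class $\kappa\in H^1(\cT)$. This class is not zero. For $w$ not vertical this
follows from (\ref{eq:KS}). For $w$ vertical, $\kappa$ is the coboundary of a
non-zero element of $H^0(I_ZL)/K\sigma$, and $H^0(\cA)=K$.

For $\omega\in H^0(L)$ the element $\theta_w\omega$ is the image of
$\omega\kappa$ under
$$
H^1(X,\cT L)\longrightarrow H^1(S,T_SL)\longrightarrow H^1(\tS,\Omega^1_{\tS}).
$$
The second map is injective, because $T_SL$ is the direct image of
$\Omega^1_{\tS}$. The kernel of the first is the image of $H^1(T_X)$. Suppose
$\theta_w$ vanishes on $\Fil^2V$. Since $H^1(T_XL)=0$, we get
\begin{equation}\label{eq:kill}
\omega'\omega\kappa=0\qquad\textrm{for all}\quad\omega,\omega'\in H^0(L).
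\end{equation}

As $I_Z$ has depth $3$, the Koszul complex of $\cA\rightarrow L$ gives an exact
sequence
$$
0\rightarrow L^{-3}\rightarrow\Lambda^3\cA\otimes L^{-2}\rightarrow
\Lambda^2\cA\otimes L^{-1}\rightarrow\cT'\rightarrow0 ,
$$
where $\cT'\subset\cT$ and $\cT/\cT'\simeq\cO_Z$. The connecting maps
$H^1(\cT'L^j)\rightarrow H^3(L^{j-3})=H^0(L^{3-j})^\vee$ commute with
multiplication by sections of $L$. For $j=0$ the map is injective by Serre
vanishing. Lift $\kappa$ to $\kappa'\in H^1(\cT')$. Multiplication by
$h\in H^0(I_ZL)$ sends $\cT$ into $\cT'L$, so (\ref{eq:kill}) gives
$h\omega'\omega\kappa'=0$. Thus $\kappa'$, viewed as a linear form on
$H^0(L^3)$, vanishes on
$$
H^0(I_ZL)\cdot H^0(L)\cdot H^0(L)=H^0(I_ZL^3).
$$
The elements of $H^1(\cT')$ with this property form a space of dimension at
most $r$. By the same argument this space contains the kernel of
$H^1(\cT')\rightarrow H^1(\cT)$, which has dimension $r$ because $H^0(\cT)=0$.
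So $\kappa'$ lies in that kernel and $\kappa=0$, a contradiction.
\end{proof}

\begin{lemma}\label{monodromy}
For $K=\CC$ the connected algebraic monodromy group of $V$ on $B_r$ is
$\SO(V)$, and that of $E$ on $B_0$ is $\SO(V)\ltimes\Hom(V,H)$.
\end{lemma}
\begin{proof}
Fix the nodes. Then $\tS$ moves in a very ample linear system on the blow-up of
$X$ at the nodes, and $V$ is its vanishing cohomology. By \cite{D2} 4.4.1 the
monodromy is finite or Zariski dense in the orthogonal group. It is not finite,
since the Hodge structure varies by Lemma \ref{torelli}.

The group for $E$ is therefore an extension of $\SO(V)$ by $\Hom(V,H')$ for a
subspace $H'\subset H$. Then $E/H'$ has reductive monodromy, so
(\ref{eq:residue}) splits modulo $H'$. Schnell \cite{Sn} Theorem 1 shows that
$H$ is spanned by the tube classes $gx-x$, where $x\in E=H_3(X,S)$ and $g$ is a
loop fixing the image of $x$ in $V$. Hence $H'=H$.
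\end{proof}

Let $\cV$ be $V$ or, on $B_0$, possibly $E$. Let $G$ be the corresponding group
of Lemma \ref{monodromy}. For a rational number $a$ let $\cV_a\subset\cV$
consist of the vectors whose image in $V$ is non-zero and has square $a$. Each
fibre of $\cV_a$ is a single $G$-orbit.

We use two facts about an admissible integral variation of mixed Hodge
structure on a smooth complex variety. For an irreducible subvariety $Z$ let
$G_Z$ be the connected algebraic monodromy group on the smooth locus of $Z$.
\begin{itemize}
\item
If $Z$ contains a Hodge generic point, then $G_Z$ is normal in the connected
monodromy group of the whole variety (\cite{An} Theorem 1).
\item
Let $C$ be a germ of an analytic curve with Zariski closure $Z$. Lift $C$
horizontally to the period torsor over $Z$, i.e. to the principal bundle of
frames under the algebraic monodromy group. Then the Zariski closure of the
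lift has dimension at least $\dim G_Z+1$ (Ax-Schanuel; \cite{BT} Theorem 1.1).
\end{itemize}

\begin{proposition}\label{AS}
Let $I\subset\cV_a$ be an irreducible subvariety of codimension $c$ which
dominates $B$. Suppose that at the generic point of $I$ there is a non-zero
$w\in\Theta$ whose horizontal lift is tangent to $I$. Then $c\leq b$. If $w$ is
vertical, then $c<b$.
\end{proposition}
\begin{proof}
If $w$ is not vertical, scale it so that it extends $\partial$. The data
$X,L,I$ are defined over a finitely generated field $K_0$. Choose a finitely
generated field $K_1\subset K$ which contains $K_0$ and $\partial K_0$ and over
which $w$ is defined, and extend $\partial|_{K_0}$ to a derivation of $K_1$. In
this way we may regard $B$ and $I$ as families over a smooth complex variety
$Y$ with a vector field $\partial$. We shrink $Y$ and $B$ so that $B\rightarrow
Y$ is a topological fibration and all fibres of $I\rightarrow B$ have
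codimension $c$.

Let $B^m$ and $I^m$ be the $m$-fold fibre products over $Y$, and let
$\cV_1\oplus\ldots\oplus\cV_m$ be the variation on $B^m$ coming from the $m$
factors. Its connected monodromy group contains normal subgroups
$G_1,\ldots,G_m$, where $G_i\simeq G$ acts only on $\cV_i$. The $m$ copies of
$w$ define a horizontal vector field on $I^m$. Take its integral curve through
a very general point. Let $C$ be the image of that curve in $B^m$ and let $Z$
be the Zariski closure of $C$.

The group $G_Z$ is normal. By Lemma \ref{torelli} the Hodge structure on the
$i$-th copy of $V$ is not constant on $Z$. So $G_Z$ acts non-trivially on it
and therefore maps onto $\SO(V)$. Then $[G_i,G_Z]\subset G_i\cap G_Z$ is a
normal subgroup of $G_i$ which maps onto $\SO(V)$. The only such subgroup is
$G_i$. Hence $G_Z$ contains $G^m$ and acts transitively on the fibres of
$\cV_a^m$.

The integral curve is a flat section of $\cV_a^m$ over $C$ which stays in
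$I^m$. So the horizontal lift of $C$ lies in the set of frames which carry one
fixed vector into $I^m$. By transitivity this set has dimension at most
$\dim Z+\dim G_Z-mc$. The Ax-Schanuel theorem gives
$$
mc\;<\;\dim Z\;\leq\;\dim Y+mb .
$$
Letting $m$ grow we find $c\leq b$. If $w$ is vertical, take $m=1$. Then $Z$
lies in a fibre over $Y$, so $c<\dim Z\leq b$.
\end{proof}

For $\lambda\in\Fil^1V$ on $B_0$ consider the map
\begin{equation}\label{eq:hessian}
\{\textrm{vertical vectors}\}\longrightarrow V/\Fil^1V,\qquad
w\mapsto\theta_w\lambda ,
\end{equation}
between two spaces of dimension $N$. We call $\lambda$ \emph{non-degenerate} if
(\ref{eq:hessian}) is bijective. In that case there is a unique
$w(\lambda)\in\Theta$ which extends $\partial$ and satisfies
$\theta_{w(\lambda)}\lambda=0$. For $\tl\in\Fil^2E$ above $\lambda$ we put
\begin{equation}\label{eq:rho}
\rho(\tl)=\theta_{w(\lambda)}\tl\;\in\;\Fil^1H/\Fil^2H .
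\end{equation}
This is a form of Griffiths' infinitesimal invariant. We will pair it with
non-zero subspaces $\Phi\subset\Fil^2H$ which satisfy
\begin{equation}\label{eq:Phi}
(\Phi+\nabla_\partial\Phi)\cap\Fil^2H=\Phi .
\end{equation}
We write $\rho_\Phi(\tl)\in\Phi^\vee$ for the restriction of
$\langle\rho(\tl),\:\cdot\:\rangle$ to $\Phi$. Finally, on $B_2$ let
$V_i\subset\Fil^2V$ be the hyperplane of sections which vanish at the node
$x_i$.

\begin{corollary}\label{transversal}
\begin{enumerate}
\item[(i)]
On $B_0$ the generic $\lambda\in\Fil^1V$ with $\lambda^2=-2$ is non-degenerate.
\item[(ii)]
If $\Phi\neq0$ satisfies \textup{(\ref{eq:Phi})}, then the rational map
$\rho_\Phi$ is not constant on $\Fil^2E\cap E_{-2}$.
\item[(iii)]
On $B_2$, for the generic $\lambda\in V_i^\perp$ with $\lambda^2=0$, the
pairing $(w,\omega)\mapsto\langle\lambda,\nabla_w\omega\rangle$ on
$\Theta\times V_i$ is perfect.
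\end{enumerate}
\end{corollary}
\begin{proof}
(i) Let $I$ be the variety of these $\lambda$. The horizontal lift of $w$ is
tangent to $I$ exactly when $\theta_w\lambda=0$. Since $c=N=b$, Proposition
\ref{AS} excludes this for vertical $w\neq0$.

(ii) We have $\rho(-\tl)=-\rho(\tl)$, so a constant $\rho_\Phi$ is zero. For
$\gamma\in\Fil^2H$ we have $\rho(\tl+\gamma)=\rho(\tl)+\theta_\partial\gamma$.
Hence $\nabla_\partial\Fil^2H$ is orthogonal to $\Phi$. As $\Fil^2H$ is
Lagrangian, this means $\nabla_\partial\Phi\subset\Fil^2H$. By (\ref{eq:Phi})
the space $\Phi$ is horizontal, and so is $\Phi^\perp\subset H$. Let
$$
I=(\Fil^2E+\Phi^\perp)\cap E_{-2}.
$$
Because $\rho_\Phi=0$, the horizontal lift of $w(\lambda)$ is tangent to $I$.
But $c=N+\dim\Phi>b$.

(iii) Both spaces have dimension $N-1$. Let $I$ be the variety of these
$\lambda$. A vector $w$ in the kernel of the pairing has a horizontal lift
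tangent to $I$. Since $c=N-1>b=N-2$, it is zero.
\end{proof}

\section{Surfaces in a Calabi-Yau threefold in large characteristic}
\label{secp}

We fix the degree bound $d$. The Calabi-Yau threefolds of degree at most $d$
form a bounded family over $\ZZ$. They have no non-zero vector fields in
characteristic $0$, and hence none in large characteristic. Polarized varieties
without vector fields form a Deligne-Mumford stack. Take an \'etale chart of
finite type which covers our threefolds, stratify it, and discard the strata
which do not dominate $\mathrm{Spec}\,\ZZ$. This gives finitely many polarized
families over integral schemes $M$, smooth over $\ZZ$, which contain all our
threefolds of large characteristic. Since $H^1(\cO)=0$, their Kodaira-Spencer
maps are injective at every point.

On each family choose $L$ so that Section \ref{sec0} applies to the fibres of
characteristic $0$. After inverting finitely many primes the varieties $B_r$
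are smooth over $M$ with geometrically irreducible fibres, the Hodge and de
Rham sheaves of $X$, $\tS$ and $(X,S)$ are locally free and commute with base
change, the Hodge spectral sequences degenerate, and (\ref{eq:residue}) is
strictly exact. The second cohomology of every geometric fibre is rationally
spanned by divisors, because this holds in characteristic $0$.

\emph{From now on $k$ is an algebraically closed field of characteristic $p$,
$K$ is a separable closure of $k(t)$, $\partial=\frac{d}{dt}$, and $X$ is the
fibre at a $K$-point of one of the schemes $M$, satisfying
\textup{(\ref{eq:KS})}.}

\begin{lemma}\label{reduction}
For $p$ large, every Calabi-Yau threefold of degree at most $d$ over an
algebraically closed field of characteristic $p$ which cannot be defined over
$\Fpb$ is obtained from such an $X$ by extension of scalars.
\end{lemma}
\begin{proof}
The threefold is a geometric fibre over a point of some $M$ whose residue field
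is not algebraic over $\Fp$. Choose a separating transcendence basis
$t,t_2,\ldots,t_n$ of that field and let $k$ be the algebraic closure of
$\Fp(t_2,\ldots,t_n)$. Then $K$ contains the residue field and $\partial$ is
not zero on it. Injectivity of the Kodaira-Spencer map gives (\ref{eq:KS}).
\end{proof}

Each of $H,V,E$ now has a horizontal increasing \emph{conjugate filtration}
$U_\bullet$. The inverse Cartier operator identifies the Frobenius pull-back of
$\Fil^i/\Fil^{i+1}$, with its canonical connection, with $U_i/U_{i-1}$. These
structures are compatible with (\ref{eq:residue}). In $V$ the subspace $U_0$ is
isotropic of dimension $N$, and $U_1=U_0^\perp$.

\begin{definition}
One says that $H$, $V$ or $E$ is \emph{ordinary} at a point if it is the direct
sum of $U_i$ and $\Fil^{i+1}$ for every $i$. The inverse Cartier operator is
then a $p$-linear bijection of $U_i\cap\Fil^i$. A vector which it preserves is
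called \emph{fixed}.
\end{definition}

For an ordinary threefold $H$ is ordinary, and this is all that we will use. If
$H$ and $V$ are ordinary, so is $E$. Over the ordinary locus the fixed vectors
in $U_i\cap\Fil^i$ form a finite \'etale cover, and they are horizontal modulo
$U_{i-1}$. We need three covers.
\begin{itemize}
\item
$J$, over the ordinary locus of $B_0$, consists of the fixed vectors
$\lambda\in U_1V\cap\Fil^1V$ with $\lambda^2=-2$.
\item
$\tJ$, defined if $H$ is ordinary, consists of the fixed vectors in
$U_2E\cap\Fil^2E$ which lie above $J$.
\item
$\Gamma$ is a connected cover of the ordinary locus of $B_2$ on which $U_0V$
has a basis $u_1,\ldots,u_N$ of fixed vectors.
\end{itemize}
On $\Gamma$ the space $U_0V$ is dual to $\Fil^2V$. So evaluation at the node
$x_i$ is represented, up to a scalar, by a vector $\sum_jv_{ij}u_j$, which
spans $U_0V\cap V_i^\perp$. We put
\begin{equation}\label{eq:v}
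v_i=(v_{i1}:\ldots:v_{iN})\;:\;\Gamma\longrightarrow\PP^{N-1}_k
\qquad(i=1,2).
\end{equation}

\begin{proposition}\label{largep}
There is a number $p_0(d)$ such that the following hold for every $X$ as above
with $p>p_0(d)$.
\begin{enumerate}
\item[(a)]
$V$ is ordinary at the generic points of $B_0$ and $B_2$.
\item[(b)]
Every generic point of $J$ is non-degenerate.
\item[(c)]
At the generic point of $\Gamma$ the differentials of $v_1$ and $v_2$ are
injective on $\Theta$.
\item[(d)]
If $H$ is ordinary and $\Phi\neq0$ satisfies \textup{(\ref{eq:Phi})}, then
$\rho_\Phi$ is not constant on any component of $\tJ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose not, and take the first assertion which fails for arbitrarily large
$p$. Choose counterexamples $(K_n,X_n)$ in one family $M$, with characteristics
tending to infinity. For each $n$ choose a component, and in case (d) a space
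$\Phi_n$, for which the assertion fails.

Fix a non-principal ultrafilter. The ultraproduct $K^*$ of the $K_n$ is
algebraically closed of characteristic $0$ and has a derivation $\partial$. We
obtain a threefold over $K^*$ satisfying (\ref{eq:KS}), to which Section
\ref{sec0} applies. Let $\KK$ be the ultraproduct of the separable closures of
the function fields $K_n(B)$. It contains $K^*(B)$, and the derivations in
$\Theta$ extend to it. The conjugate filtrations and the chosen fixed vectors
give subspaces and vectors over $\KK$ with the same horizontality properties.
It suffices to prove the assertion for these.

We use the following observation. Let $Z\rightarrow B$ be a bundle built from
$V$ or $E$ whose fibres are $G$-orbits. \emph{A point $z\in Z(\KK)$ over the
generic point of $B$ which is horizontal for all vertical derivations is the
generic point of $Z$.} Indeed, its Zariski closure over $K^*$ is stable under
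the connection. After descending to a finitely generated field and embedding
this in $\CC$, the fibres of the closure are stable under monodromy, and Lemma
\ref{monodromy} applies.

(a) The group $\SO(V)$ is transitive on isotropic $N$-planes. So $U_0V$ is the
generic one. It meets $\Fil^1V$ in $0$, which means that $V$ is ordinary.

(b) Take $z=(U_0V,\lambda\bmod U_0V)$. By Witt's theorem $\SO(V)$ is transitive
on pairs consisting of an isotropic $N$-plane $U$ and a vector of square $-2$
in $U^\perp/U$. When $U\cap\Fil^1V=0$, such a vector has a unique lift to
$\Fil^1V$. Every $\lambda'\in\Fil^1V$ of square $-2$ is obtained in this way:
take for $U$ an isotropic subspace of $\lambda'^\perp$ dual to $\Fil^2V$. So
$\lambda$ is generic, and Corollary \ref{transversal}(i) applies.

(c) The pairs consisting of an isotropic line in $V_i^\perp$ and an isotropic
$N$-plane containing it form an irreducible variety, which is birational to the
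variety of isotropic $N$-planes. So $\lambda=\sum_jv_{ij}u_j$ spans the generic
isotropic line in $V_i^\perp$. Suppose $dv_i(w)=0$. Since the $u_j$ are
horizontal, $\nabla_w\lambda$ is a multiple of $\lambda$. Hence
$\langle\lambda,\nabla_w\omega\rangle=-\langle\nabla_w\lambda,\omega\rangle=0$
for all $\omega\in V_i$. Corollary \ref{transversal}(iii) gives $w=0$.

(d) The spaces $U_1H$ and $\Phi$ are defined over $K^*$, and $\Phi$ satisfies
(\ref{eq:Phi}). Take $z=(U_1E,\tl\bmod U_1E)$. Here $U_1E$ meets $H$ in $U_1H$
and maps onto $U_0V$. The group $\Hom(V,H)$ is transitive on the pairs of this
kind lying above a given pair as in (b). So $G$ is transitive and $z$ is
generic. As in (b), every vector of $\Fil^2E\cap E_{-2}$ is the lift to
$\Fil^2E$ belonging to some such pair. So $\tl$ is the generic point of
$\Fil^2E\cap E_{-2}$. By Corollary \ref{transversal}(ii) the value
$\rho_\Phi(\tl)$ is not defined over $K^*$.
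\end{proof}

From now on $p>p_0(d)$. We take $p_0(d)\geq7$.

\section{Canonical coordinates near a surface with two nodes}
\label{secnodes}

We spread $X$ out over a smooth affine curve $T$ over $k$ with function field
inside $K$. We allow ourselves to replace $T$ by \'etale covers of open
subsets. The linear systems $|L|$ form a projective bundle $P\rightarrow T$ of
dimension $N+1$. The cover $\Gamma$ spreads out to an irreducible $k$-variety
of dimension $N-1$, again called $\Gamma$, with tangent spaces $\Theta$. By
Proposition \ref{largep}(c) we may shrink $\Gamma$ so that $v_1$ and $v_2$ are
\'etale and $v_{11},v_{21}$ vanish nowhere.

Hrushovski's theorem (\cite{H}; \cite{Va} Theorem 0.1) says that for two
dominant morphisms $v_1,v_2$ from an irreducible variety over $\Fpb$ to
projective space the equation
\begin{equation}\label{eq:hrush}
v_2(\gamma)=v_1(\gamma)^{(p^e)}
\end{equation}
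has a solution for every large $e$. Here $(p^e)$ raises all coordinates to the
power $p^e$.

\begin{lemma}\label{hrush}
Let $\Gamma'$ be an irreducible variety \'etale over $\Gamma$. For every large
$e$ Equation \textup{(\ref{eq:hrush})} has a solution $\gamma\in\Gamma'(k)$.
\end{lemma}
\begin{proof}
Spread $\Gamma'$ out to a family with geometrically irreducible fibres over an
integral $\Fpb$-variety, so that $v_1,v_2$ remain \'etale. The differential of
Frobenius is zero, so the scheme of solutions of (\ref{eq:hrush}) is \'etale
over the base. For large $e$ it meets a chosen closed fibre, and therefore also
the generic fibre.
\end{proof}

A line bundle $\lambda$ on a smooth surface $i:S\hookrightarrow X$ will be
called \emph{vanishing} if its intersection number with every divisor of $X$,
over the algebraic closure, is zero. Then $i_*\lambda$ is homologically trivial
and the class of $\lambda$ lies in $V$. This class is horizontal and is
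represented by logarithmic forms. So if $V$ is ordinary at $S$ and
$\lambda^2\equiv-2\bmod p$, it is a point of $J$.

\begin{theorem}\label{density}
The surfaces $S\in B_0(K)$ which carry a vanishing line bundle $\lambda$ with
$\lambda^2\equiv-2\bmod p$ are Zariski dense in $|L|$.
\end{theorem}
\begin{proof}
Let $P^\circ\subset P$ be a dense open set over which the surfaces are smooth,
$V$ is ordinary and all points of $J$ are non-degenerate. By Proposition
\ref{largep} every sufficiently small open set qualifies. So it suffices to
find one surface as in the theorem in $P^\circ(K)$.

The map $\Gamma\rightarrow P$ is unramified. After replacing $\Gamma$ and $P$
by \'etale neighbourhoods, $\Gamma$ is defined in $P$ by two functions
$\Delta_1,\Delta_2$ with independent differentials, and near the $i$-th node
the family of surfaces has the equation $xy+z^2=\Delta_i$. Let $P'$ be the
smooth cover defined by
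$$
s_1^2=\Delta_1\,,\qquad s_2^2=\Delta_2 .
$$
Over $P'$ the family has a simultaneous resolution $\cY$, a smooth proper
algebraic space \cite{Ar}. Over the divisor $s_i=0$ it contains the exceptional
curve $\delta_i$.

Choose a function $g\neq0$ on $P'$ which vanishes outside the preimage of
$P^\circ$. Write
\begin{equation}\label{eq:g}
g=s_2^{m}g_1\,,\qquad g_1|_{s_2=0}=s_1^{n}g_2
\end{equation}
with $g_2|_\Gamma\neq0$. By Lemma \ref{hrush} there are an integer $e\geq1$
with $p^e>n$ and a solution $\gamma$ of (\ref{eq:hrush}) with
$g_2(\gamma)\neq0$. Let $R$ be the completed local ring of $P'$ at $\gamma$.

Consider the formal Brauer group of $\cY$ over $R$, i.e. the functor
$\mathfrak n\mapsto H^2(\cY,1+\mathfrak n\otimes_R\cO_\cY)$ on nilpotent
$R$-algebras \cite{AM}. It is a smooth formal group. Its Lie algebra is
$H^2(\cY,\cO)$, with the $p$-operation given by Frobenius. Since the closed
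fibre is ordinary, the group is isomorphic to $\widehat{\mathbb G}_m^N$. We
choose the isomorphism so that along $\Gamma$ the resulting basis of the Lie
algebra is the image of $u_1,\ldots,u_N$.

A line bundle on the closed fibre has an obstruction class in this group, with
coordinates in $1+\mathfrak m_R$. The class is multiplicative in the bundle,
and the bundle extends over an Artinian quotient of $R$ exactly when its class
becomes trivial there. Since $\delta_i$ extends over $s_i=0$, its class has the
form
\begin{equation}\label{eq:q}
q_i=(1+s_ia_{i1},\ldots,1+s_ia_{iN})\qquad\textrm{with}\quad a_{ij}\in R.
\end{equation}
Along $\Gamma$ the vector $(a_{ij})_j$ is the first order obstruction in the
direction $s_i$. It is the image in $H^2(\tS,\cO)$ of the obstruction in
$H^1(\delta_i,\cO_{\delta_i}(\delta_i))$ to deforming the curve. The latter is
a generator, because $\delta_i$ has normal bundle $\cO(-1)^2$ in the small
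resolution of $xy+z^2=s_i^2$. The map to $H^2(\tS,\cO)$ is dual to the
restriction of $2$-forms to $\delta_i$, i.e. to evaluation at $x_i$. Therefore
\begin{equation}\label{eq:av}
(a_{i1}:\ldots:a_{iN})=v_i\qquad\textrm{along}\quad\Gamma ,
\end{equation}
and $a_{11},a_{21}$ are units.

Now consider the $N$ equations
\begin{equation}\label{eq:branch}
s_2a_{21}=(s_1a_{11})^{p^e}\,,\qquad
\frac{a_{2j}}{a_{21}}=\left(\frac{a_{1j}}{a_{11}}\right)^{p^e}
\quad\textrm{for}\quad j=2,\ldots,N.
\end{equation}
They hold at $\gamma$ by (\ref{eq:hrush}) and (\ref{eq:av}). The right hand
sides have differential zero. Because $v_2$ is \'etale, the differentials of
the left hand sides together with $ds_1$ form a basis of the cotangent space.
So (\ref{eq:branch}) defines a smooth formal curve $\mathrm{Spec}\,k[[s_1]]$.
On it $s_2$ has order $p^e>n$, so $g$ does not vanish identically, by
(\ref{eq:g}). The generic point of the curve thus maps into $P^\circ$ and gives
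a smooth surface $S$.

Equations (\ref{eq:q}) and (\ref{eq:branch}) show $q_2=q_1^{p^e}$ on the curve.
So $\cO(\delta_2-p^e\delta_1)$ extends to all infinitesimal neighbourhoods of
the closed fibre. The extensions are compatible since $H^1(\tS,\cO)=0$, and
they algebraize by Grothendieck's existence theorem. We obtain a line bundle
$\lambda$ on $S$ with $\lambda^2=-2-2p^{2e}$. It is vanishing, because the
curves $\delta_i$ are contracted in the threefold. Its class is a point of $J$
and hence is non-degenerate.

Let $w$ be the image of $\frac{d}{ds_1}$ in the tangent space of $P$ at $S$. It
is not zero, as $w(\Delta_1)=2s_1$. Since $\lambda$ is horizontal and lies in
$\Fil^1V$, we have $\theta_w\lambda=0$. By non-degeneracy $w$ is not vertical,
so $S$ lies over the generic point of $T$. Thus $(S,\lambda)$ gives a geometric
point of the relative Picard scheme of the universal surface over the
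$K$-variety $B_0$. The tangent space at this point is the kernel of
(\ref{eq:hessian}), which is zero. So the point is \'etale over $K$, and
$(S,\lambda)$ is defined over $K$.
\end{proof}

\section{Extensions of ordinary CY3 crystals}
\label{secext}

\emph{In this section $H$ is ordinary.} Let $W$ be the ring of Witt vectors of
$k$. Let $A$ be the completed strict henselization of $W[t]$ at $(p)$, a
discrete valuation ring with residue field $K$. It carries the derivation
$\partial$ and the lift of Frobenius $\phi$ with $\phi(t)=t^p$. We view
$F$-crystals and $F$-isocrystals over $K$ as modules over $A$ and $A[\frac1p]$
with operators $\nabla=\nabla_\partial$ and $F$. An $F$-isocrystal has an
increasing slope filtration $U_\bullet$ \cite{K}. Since $K$ is separably
closed, a unit $F$-crystal has a basis of vectors fixed by $F$, and such
vectors are horizontal.

Because $M$ and $B_0$ are smooth, $X$ and any $S\in B_0(K)$ lift to $A$. The de
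Rham cohomology of the lifts gives $F$-crystals $\bH,\bV,\bE$ which lift
$H,V,E$ and the sequence (\ref{eq:residue}). They are divisible:
$F(\Fil^i)$ is divisible by $p^i$, and $p^{-i}F$ induces the inverse Cartier
operator (Mazur's theorem; see \cite{Fa} for the relative logarithmic case). If
such a crystal is ordinary modulo $p$, then its slope filtration lifts the
conjugate filtration, $U_i/U_{i-1}$ is a unit $F$-crystal twisted by $(-i)$,
and the crystal is the direct sum of the modules $U_i\cap\Fil^i$ (\cite{D1}
\S1.3, \cite{K}).

Let $\Hab\subset\bH[\frac1p]$ be the largest sub-$F$-isocrystal with all slopes
in $[1,2]$. Let $Q$ be the image of $U_1\bH$ in
$$
U_1\bH[\textstyle\frac1p]\,/\,(U_0\bH[\frac1p]+U_1\Hab).
$$
It has a basis of horizontal vectors on which $F$ acts as $p$. Put
$\Psi=p^{-2}F-1$. On the coordinates in this basis $\Psi$ acts as
$p^{-1}\phi-1$. Comparing valuations one sees, for $c\in A[\frac1p]$,
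\begin{equation}\label{eq:dwork}
p^{-1}\phi(c)-c\in A\quad\Longleftrightarrow\quad c\in pA .
\end{equation}
It follows that the $\ZZ_p$-module
$$
\Sigma=(Q\oplus Q)\,/\,\{(\Psi c,\nabla c)\mid c\in pQ\}
$$
is torsion free. The second coordinate defines a homomorphism
\begin{equation}\label{eq:second}
\Sigma\longrightarrow Q/pQ .
\end{equation}

Let $\bD$ be an extension of $F$-isocrystals of $A[\frac1p](-2)$ by
$\bH[\frac1p]$. Choose $x\in U_2\bD$ which maps to $1$ and satisfies
$\Psi x\in U_1\bD=U_1\bH[\frac1p]$. Then also $\nabla x\in U_1\bH[\frac1p]$, so
$(\Psi x,\nabla x)$ has a class in $\Sigma[\frac1p]$. Changing $x$ by an
element of $U_1\bD$ does not change this class. The remaining freedom is the
$\QQ_p$-space of vectors killed by $\Psi$ in $(U_2\bH/U_1\bH)[\frac1p]$. It
changes the class by an element of a finite dimensional subspace
$\Pi\subset\Sigma[\frac1p]$. We obtain an invariant
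$$
\alpha(\bD)\in\Sigma[\textstyle\frac1p]/\Pi ,
$$
which is additive in $\bD$. It is zero if $\bD$ is induced from an extension by
$\Hab$, since $x$ can then be chosen in that extension. One may think of
$\alpha(\bD)$ as a Serre-Tate parameter of $U_2\bD/U_0\bD$, and of
(\ref{eq:second}) as its logarithmic derivative.

Let $\lambda$ be a vanishing line bundle on $S\in B_0(K)$. Its class in $\bV$
is horizontal and satisfies $F\lambda=p\lambda$. Pulling (\ref{eq:residue})
back along this class gives an extension $\bE_\lambda$ of $A(-2)$ by $\bH$. We
put $\alpha(\lambda)=\alpha(\bE_\lambda[\frac1p])$.

\begin{lemma}\label{algequiv}
Let $\lambda_j$ be vanishing line bundles on surfaces $S_j\in B_0(K)$. If the
cycle $\sum n_j\,i_*\lambda_j$ is algebraically equivalent to zero over the
algebraic closure of $K$, then $\sum n_j\alpha(\lambda_j)=0$.
\end{lemma}
\begin{proof}
We work rationally. The absolute crystalline cohomology of $X$ over $W$ is
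computed by the mapping fibre of $\nabla$ on the crystalline cohomology over
$A$. So the absolute class \cite{GM} of a homologically trivial $1$-cycle lies
in the cokernel of $\nabla$ on $\bH[\frac1p]$. This is its crystalline
Abel-Jacobi invariant, an extension class of modules with connection. It is
additive, respects rational equivalence and commutes with correspondences. The
Gysin triangle, of which (\ref{eq:residue}) is the cohomology sequence, shows
that the invariant of $i_*\lambda$ is $\bE_\lambda[\frac1p]$. Forgetting
Frobenius loses no information about these extensions, because $\Psi$ is
surjective on the horizontal vectors of $\bH[\frac1p]$, which form an
isocrystal over the algebraically closed field $k$.

An algebraically trivial cycle is the image of a divisor of degree $0$ on a
smooth projective curve $C$ under a correspondence. These data are defined over
$K^{1/p^n}$ for some $n$. Over that field the Abel-Jacobi extension is induced
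along a morphism $H^1_{\mathrm{cris}}(C)(-1)\rightarrow\bH[\frac1p]$, whose
image has slopes in $[1,2]$. Pull-back from $K$ to $K^{1/p^n}$ is an
equivalence on $F$-isocrystals. So the extension is induced from one by $\Hab$.
\end{proof}

The cup product makes $U_2H\cap\Fil^2H$ dual to $U_1H/U_0H$. Let
$\Phi_2\subset U_2H\cap\Fil^2H$ be the dual of the quotient $Q/pQ$, and put
$$
\Phi=\Fil^3H\oplus\Phi_2 .
$$
Since $\Fil^3H$ is orthogonal to $\Fil^1H$, we may view $\rho_\Phi$ as a map
with values in $Q/pQ$.

\begin{lemma}\label{Phi}
This space $\Phi$ satisfies \textup{(\ref{eq:Phi})}.
\end{lemma}
\begin{proof}
As $U_1H\cap\Fil^2H=0$, it suffices to show $\nabla\Phi\subset\Phi+U_1H$. For
$\Phi_2$ this holds because $Q$ is a quotient crystal. For $\Fil^3H$ we must
show that $\nabla\Fil^3H$ is orthogonal to the kernel of
$U_1H\cap\Fil^1H\rightarrow Q/pQ$. For this it is enough to span that kernel by
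horizontal vectors, since it is orthogonal to $\Fil^3H$.

The kernel of $U_1\bH/U_0\bH\rightarrow Q$ has a basis consisting of images of
horizontal vectors $y'\in U_1\Hab$ with $Fy'=py'$. Let
$y\in U_1\bH\cap\Fil^1\bH$ have the same image as $y'$. Then $y=y'+ce_0$, where
$c\in A[\frac1p]$ and $e_0$ is a generator of $U_0\bH$ fixed by $F$. By
divisibility
$$
(p^{-1}F-1)y=(p^{-1}\phi(c)-c)\,e_0
$$
lies in $\bH$. So $c\in pA$ by (\ref{eq:dwork}), and
$\nabla y=(\partial c)e_0\equiv0\bmod p$.
\end{proof}

\begin{lemma}\label{integral}
Let $V$ be ordinary at $S\in B_0(K)$. Let $\lambda$ be a vanishing line bundle
on $S$ with $\lambda^2\equiv-2\bmod p$ whose class is non-degenerate. Then
$\alpha(\lambda)$ is represented by an element of $\Sigma$ whose image under
\textup{(\ref{eq:second})} is $\rho_\Phi(\tl)$, for some $\tl\in\tJ(K)$ above
$\lambda$.
\end{lemma}
\begin{proof}
The class $\lambda$ lies in $U_1\bV$. It is primitive in $U_1\bV/U_0\bV$ since
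its square is a unit. So $U_2\bE_\lambda/U_1\bH$ is a saturated subcrystal of
$U_2\bE/U_1\bE$, and hence a twist of a unit $F$-crystal. Therefore there is
$x\in U_2\bE_\lambda$ above $\lambda$ which is fixed by $p^{-2}F$ modulo
$U_1\bH[\frac1p]$. In particular $\nabla x\in U_1\bH$.

Modulo $p$ the class $\lambda$ lies in $\Fil^1V$, and $H=\Fil^2H\oplus U_1H$.
So we can change $x$ by an element of $U_1\bH$ to arrange that $\tl=x\bmod p$
lies in $\Fil^2E$. Then $\tl$ is a point of $\tJ$. Write $x=x'+py$ with
$x'\in U_2\bE\cap\Fil^2\bE$ and $y\in U_1\bE$. We have
$$
Fx'\in p^2\bE\,,\qquad Fy\in p\bE+U_0\bE\,,\qquad U_0\bE=U_0\bH .
$$
So $\Psi x$ is integral modulo $U_0\bH[\frac1p]$, and $(\Psi x,\nabla x)$
defines an element of $\Sigma$.

The $K$-point $S$ determines the tangent vector $w:f\mapsto\partial(f(S))$,
which extends $\partial$. The connection on the fibre of $E$ at $S$ is
$\nabla_w$. Since $\lambda$ is horizontal, $\theta_w\lambda=0$ and so
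$w=w(\lambda)$. By (\ref{eq:rho}) the image of $\nabla x$ in $H/\Fil^2H$ is
$\rho(\tl)$.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{main}
For every $d$ there is a number $p_0(d)$ with the following property. Let $X$
be an ordinary Calabi-Yau threefold over an algebraically closed field of
characteristic $p>p_0(d)$, having a projective embedding of degree at most $d$.
If $X$ cannot be defined over $\Fpb$, then
$$
\dim_\QQ\,\Griff(X)\otimes\QQ=\infty .
$$
\end{theorem}
\begin{proof}
The Griffiths group does not change under extension of algebraically closed
fields. So by Lemma \ref{reduction} we may work with a threefold over $K$ as
above and its Griffiths group over the algebraic closure of $K$.

Consider all pairs $(S,\lambda)$ as in Lemma \ref{integral}. By Theorem
\ref{density} and Proposition \ref{largep}(a),(b) the surfaces $S$ which occur
are Zariski dense in $B_0$. Suppose that the cycles $i_*\lambda$ span a finite
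dimensional subspace of $\Griff(X)\otimes\QQ$. By Lemma \ref{algequiv} the
$\alpha(\lambda)$ span a finite dimensional $\QQ_p$-space. Since $\Pi$ has
finite dimension, their representatives from Lemma \ref{integral} lie in a
$\ZZ_p$-submodule $\Lambda\subset\Sigma$ of finite rank. As $\Sigma$ is torsion
free, $\Lambda/p\Lambda$ is finite. So the image of $\Lambda$ under
(\ref{eq:second}) is finite.

Thus $\rho_\Phi$ takes only finitely many values on a subset of $\tJ(K)$ with
dense image in $B_0$. It is therefore constant on some component of $\tJ$. In
view of Lemma \ref{Phi} this contradicts Proposition \ref{largep}(d).
\end{proof}

\begin{remark}
The proof gives a little more than the statement. Infinitely many independent
cycles lie on smooth members of the single linear system $|L|$, and they are
defined over the separably closed field $K$. So for a non-isotrivial family of
ordinary Calabi-Yau threefolds of degree at most $d$ over a curve over $\Fpb$,
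with $p>p_0(d)$, the rank of the group of $1$-cycles on the generic fibre
modulo algebraic equivalence is unbounded over the finite separable covers of
the curve.

The parameter $t$ is indispensable in Section \ref{secnodes}. For a fixed
threefold over $\Fpb$ the surfaces with two nodes have only $N-2$ moduli, one
fewer than the number of equations in (\ref{eq:hrush}).
\end{remark}

\end{document}
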